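\documentclass[a4paper,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\M}{\mathcal M}
\newcommand{\eps}{\varepsilon}
\newcommand{\rad}{\mathrm{rad}}
\newcommand{\ps}[2]{\langle #1,#2\rangle}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title[Cubic-quintic ground states]{Sharp orbital stability of ground states in the cubic-quintic Schr\"odinger equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the stability of every ground state of the cubic-quintic nonlinear Schr\"odinger equation in dimensions two and three. In dimension two, the mass has a positive derivative with respect to the frequency, so all ground states are orbitally stable and minimize the energy at fixed mass. In dimension three, the mass has exactly one critical point, which is a non-degenerate minimum, and a ground state is stable if and only if its frequency is larger than the critical one. This proves conjectures of Killip, Oh, Pocovnicu and Visan, and of Carles and Sparber. The two-dimensional result follows from a concavity criterion which holds for general nonlinearities in any dimension $d\ge2$.
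\end{abstract}
\maketitle

\section{Introduction and main results}\label{sec:intro}

\subsection{Basic setting}
This paper is about the solitary waves of
\begin{equation}\label{eq:nls}
 i\partial_tu+\frac12\Delta u=-|u|^2u+|u|^4u,\quad x\in\R^d,\quad d=2,3.
\end{equation}
The flow is global in $H^1(\R^d)$ (see \cite{Zhang06} for $d=3$), and it preserves
\[
 M(u)=\|u\|_{L^2}^2,\qquad
 E(u)=\frac12\|\nabla u\|_{L^2}^2-\frac12\|u\|_{L^4}^4+\frac13\|u\|_{L^6}^6.
\]
For each $\omega\in\,]0,\frac3{16}[$, and for no other frequency, the equation
\begin{equation}\label{eq:soliton}
 -\frac12\Delta\phi+\omega\phi-\phi^3+\phi^5=0
\end{equation}
has a positive radial solution $\phi_\omega\in H^1(\R^d)$. It is unique, and is called the \emph{ground state}. We set
\[
 \M(\omega)=M(\phi_\omega),
\]
and we write $\mathcal E(\mu)$ for the set of minimizers of $E$ under the constraint $M(u)=\mu$.

\begin{definition}
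The ground state $\phi_\omega$ is \emph{orbitally stable} if, for each $\eps>0$, every solution of \eqref{eq:nls} which starts close enough to $\phi_\omega$ in $H^1$ stays for all time within $H^1$-distance $\eps$ of the orbit
\[
 \mathcal O_\omega=\{e^{i\theta}\phi_\omega(\cdot-y);\ \theta\in\R,\ y\in\R^d\}.
\]
If not, it is \emph{unstable}.
\end{definition}

By \cite{Weinstein86,GSS}, stability is governed by the sign of $\M'(\omega)$. For $d=1$ the profile is explicit, and this sign was found in \cite{Ohta95}. For $d\ge2$, neither a formula nor a scaling law is available for $\M$.

\subsection{Two-dimensional case}
Let $Q$ be the positive radial solution of $-\frac12\Delta Q+Q=Q^3$ on $\R^2$. Carles and Sparber \cite{CS} proved that solutions with finite variance and $M(u)\le M(Q)$ scatter. The variance assumption is now known to be unnecessary: see \cite{Cheng} below the threshold, \cite{Murphy} for radial data at the threshold, and \cite{YZL} in general.

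Above the threshold, it is shown in \cite{CS} that $\mathcal E(\mu)$ is non-empty and stable as a set for each $\mu>M(Q)$. The stability of an individual ground state is obtained in \cite{CS,LRN} for $\omega$ close to $0$ or to $\frac3{16}$. It is conjectured in \cite{CS} that every ground state is stable and is an energy minimizer; see \cite{CKS} for numerical evidence. Our first result proves both statements.

\begin{theorem}[Ground states in 2D]\label{theo:2D}
Let $d=2$. Then $\M'(\omega)>0$ for every $\omega\in\,]0,\frac3{16}[$. Moreover:
\begin{enumerate}
\item Every ground state is orbitally stable.
\item The map $\M$ is a diffeomorphism from $]0,\frac3{16}[$ onto $]M(Q),\infty[$.
\item For every $\omega$, we have $\mathcal E(\M(\omega))=\mathcal O_\omega$.
\end{enumerate}
\end{theorem}

Thus, on a given sphere of $L^2(\R^2)$, either all finite energy solutions scatter, or there is exactly one ground state, and it is stable.

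\subsection{Three-dimensional case}
For $d=3$, ground states are unstable near $\omega=0$ and stable near $\omega=\frac3{16}$ (\cite{CS,LRN}). Killip, Oh, Pocovnicu and Visan \cite[Conjecture~2.3]{KOPV} predicted that $\M$ first decreases and then increases. We prove a stronger statement, which also decides stability at the turning point.

\begin{theorem}[Ground states in 3D]\label{theo:3D}
Let $d=3$. There exists $\omega_*\in\,]0,\frac3{16}[$ such that
\[
 \M'<0\ \text{ on }\,]0,\omega_*[,\qquad
 \M'>0\ \text{ on }\,]\omega_*,\tfrac3{16}[,\qquad \M''(\omega_*)>0.
\]
Moreover:
\begin{enumerate}
\item $\phi_\omega$ is orbitally stable if and only if $\omega>\omega_*$.
\item The number of ground states of mass $\mu$ is $0$, $1$ or $2$, according as $\mu$ is smaller than, equal to, or larger than $\M(\omega_*)$.
\item Whenever $\mathcal E(\mu)$ is non-empty, it consists of a single orbit $\mathcal O_\omega$.
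\end{enumerate}
\end{theorem}

\begin{remark}
Monotonicity and stability at all frequencies have been announced in the preprints \cite{ZZ,ZWZ} for $d=3$, and in \cite{JWXZZ} for $d=2$. Our proofs are independent of these works, and we have not checked the argument of \cite{JWXZZ}. The threshold asserted in \cite[Theorem~1.4]{ZWZ} cannot be the correct one. It is the frequency at which $\beta:=\|\phi_\omega\|_{L^6}^6/\|\nabla\phi_\omega\|_{L^2}^2$ equals $\frac13$, in the normalization \eqref{eq:general} below. However, $\M'<\frac{3\beta-1}{2\omega}\M$ by \cite{KOPV}, so the ground states on both sides of that frequency are unstable.
\end{remark}

\subsection{General nonlinearities}
A dilation of $x$ removes the factor $\frac12$ from \eqref{eq:soliton} and multiplies $M$ and $E$ by constants. From now on we use this normalization, and consider more generally
\begin{equation}\label{eq:general}
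 -\Delta\phi+\omega\phi=f(\phi),\qquad f(\phi)=n\big(\phi^{4/d}\big)\phi,\qquad \omega>0.
\end{equation}
Let $L$ be the restriction of $-\Delta+\omega-f'(\phi)$ to radial functions. Along a smooth branch of solutions, $L\partial_\omega\phi=-\phi$, and so $\M'=-2\ps{\phi}{L^{-1}\phi}$.

\begin{theorem}[Concavity criterion]\label{theo:concave}
Let $d\ge2$, and let $\phi\in H^1\cap C^2(\R^d)$ be a positive radial solution of \eqref{eq:general} with $\phi'(r)<0$ for $r>0$. Set $\sigma_0=\phi(0)^{4/d}$. Assume that $n\in C([0,\sigma_0])\cap C^2(]0,\sigma_0])$ satisfies
\[
 n(0)=0,\qquad n''\le0,\qquad n''\not\equiv0 .
\]
Then $L$ is invertible, it has exactly one negative eigenvalue, and $\ps{\phi}{L^{-1}\phi}<0$.
\end{theorem}

The excluded case of a linear $n$ is the $L^2$-critical power, for which $\M'=0$. For $d=2$, the criterion covers $n(\sigma)=\sigma-\sigma^2$, as well as $\sigma/(1+\sigma)$ and $-\sigma\log\sigma$.

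\begin{corollary}[Double powers]\label{cor:power}
Let $d\ge2$ and $f(\phi)=\phi^q-\phi^p$, where
\[
 1<q\le1+\frac4d,\qquad p>q,\qquad p+q\ge2+\frac4d .
\]
Then $\M'(\omega)>0$ at every frequency for which a ground state exists.
\end{corollary}

Lewin and Rota Nodari \cite[Conjecture~2]{LRN} expect this to hold without the last condition, which is automatic when $p\ge1+\frac4d$. For $d=3$, their prediction was recently proved in full by Luo \cite{Luo}, who also obtained a unique non-degenerate minimum of $\M$ when $q$ is slightly larger than $\frac73$. These results do not include the cubic-quintic equation. We do not treat the range $p+q<2+\frac4d$, nor any case with $q>1+\frac4d$ other than that of Theorem~\ref{theo:3D}.

\smallbreak
Our main tool is to describe a mass-preserving perturbation by the radial displacement which produces it. This point of view is classical for the pulsations of gaseous stars (\cite{LP}, see also \cite{LZ}), and underlies displacement convexity \cite{McCann}. Testing $L$ on the generator of dilations, as in \cite{KOPV,LRN}, corresponds to a single displacement and gives upper bounds on $\M'$. Working with all displacements gives lower bounds.

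In Section~\ref{sec:prelim}, we collect known facts and compute the second variation. Theorem~\ref{theo:concave} and its corollary are proved in Section~\ref{sec:concave}. Section~\ref{sec:apriori} contains pointwise estimates on the three-dimensional profile. They are used in Section~\ref{sec:critical} to show that $\M''>0$ at each critical point of $\M$. Section~\ref{sec:stability} completes the proofs of Theorems~\ref{theo:2D} and~\ref{theo:3D}.

\section{Ground states and radial displacements}\label{sec:prelim}

\subsection{Known properties}
The following facts are taken from \cite[Theorems~2--4]{LRN}, \cite[Section~2]{KOPV} and \cite[Sections~3--4]{CS}.

\begin{proposition}\label{prop:known}
Let $d=2$ or $3$, and $f(\phi)=\phi^3-\phi^5$.
\begin{enumerate}
\item Up to translations, $\phi_\omega$ is the only positive solution in $H^1$. It is smooth, satisfies $\phi_\omega'<0$ for $r>0$, and depends analytically on $\omega$.
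\item $L$ is invertible and has exactly one negative eigenvalue. In particular, a subspace of $H^1_\rad$ on which $\ps{Lv}{v}\le0$ has dimension at most one.
\item $\M(\omega)\to\infty$ as $\omega\to\frac3{16}$. As $\omega\to0$, $\M(\omega)\to M(Q)$ if $d=2$, and $\M(\omega)\to\infty$ if $d=3$.
\item $\phi_\omega$ is orbitally stable if $\M'(\omega)>0$, and unstable if $\M'(\omega)<0$.
\item Every element of $\mathcal E(\mu)$ belongs to some orbit $\mathcal O_\omega$. For $d=2$ and $\mu>M(Q)$, the set $\mathcal E(\mu)$ is non-empty.
\end{enumerate}
\end{proposition}

\subsection{The second variation}
Let $\phi$ be as in Theorem~\ref{theo:concave}, for now without any condition on $n''$; we only ask that $f$ be $C^1$ up to $0$. A dot denotes differentiation with respect to $\tau=\log r$. Integrals written without a differential are taken over $\R$ with respect to $d\tau$, and the unit sphere is given measure one. We set
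\[
 s=-\frac{r\phi'}{\phi},\quad \lambda=\frac d2-s,\quad N=r^{d-2}\phi^2,\quad
 \sigma=\phi^{4/d},\quad h=\frac{f(\phi)}\phi-f'(\phi)=-\frac4d\sigma n'(\sigma).
\]
Then $s>0$, $s=O(r^2)$ at the origin, $s/r\to\sqrt\omega$ at infinity, and
\begin{equation}\label{eq:s}
 \dot N=2(\lambda-1)N,\qquad \dot s=s^2-(d-2)s+r^2(n-\omega).
\end{equation}
Since $L\phi=h\phi$, we have
\[
 \ps{L(\phi z)}{\phi z}=\int N(\dot z^2+r^2hz^2)=:\mathfrak q(z).
\]
The corresponding operator is
$\mathcal Az:=r^2\phi^{-1}L(\phi z)=-\ddot z-2(\lambda-1)\dot z+r^2hz$.
From $L(r\phi')=2(n-\omega)\phi$, we get
\[
 \mathcal A\lambda=r^2k,\qquad k=2(n-\sigma n'-\omega).
\]
Two more coefficients will appear:
\begin{equation}\label{eq:CH}
 C=-\frac12r^d\phi^2\dot k=-\frac4d\,r^d\phi^2s\,\sigma^2n''(\sigma),\qquad
 H=6\dot s+4\lambda+r^2h .
\end{equation}

Let $X=\{v\in H^1_\rad;\ \ps{v}{\phi}=0\}$. To $v\in X$ we associate
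\begin{equation}\label{eq:xi}
 \xi=\frac2{r^d\phi^2}\int_0^r\phi(y)v(y)\,y^{d-1}dy,\qquad\zeta=\dot\xi,
 \qquad\text{so that}\qquad v=\phi\Big(\lambda\xi+\frac\zeta2\Big).
\end{equation}
The function $\xi\equiv1$ corresponds to the $L^2$-invariant dilation. Let $X_0$ consist of the smooth elements of $X$ with compact support in $\R^d\setminus\{0\}$. As $d\ge2$, $X_0$ is dense in $X$. For $v\in X_0$, the function $\xi$ has compact support in $\tau$.

\begin{lemma}\label{lem:identity}
For $v\in X_0$,
\begin{equation}\label{eq:identity}
 \ps{Lv}{v}=\frac14\int N\big(\dot\zeta^2+H\zeta^2\big)+\int C\xi^2 .
\end{equation}
\end{lemma}

\begin{proof}
We expand $\mathfrak q(\lambda\xi+\zeta/2)$. The equation for $\lambda$ gives
\[
 \mathfrak q(\lambda\xi)=\int N\big(\lambda^2\zeta^2+r^2k\lambda\xi^2\big).
\]
The cross term is
\begin{align*}
 \int N\zeta\,\mathcal A(\lambda\xi)
 &=\int N\zeta\big(r^2k\xi+2\dot s\zeta-\lambda\dot\zeta-2(\lambda-1)\lambda\zeta\big)\\
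 &=\int N\Big(r^2k\xi\zeta+\big(\tfrac32\dot s-\lambda^2+\lambda\big)\zeta^2\Big),
\end{align*}
where we integrated $\zeta\dot\zeta$ by parts. Adding $\frac14\mathfrak q(\zeta)$, we obtain the first integral in \eqref{eq:identity}, together with
\[
 \int r^d\phi^2k(\lambda\xi^2+\xi\zeta)=\frac12\int k\,\frac{d}{d\tau}\big(r^d\phi^2\xi^2\big)=\int C\xi^2 .\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:abstract}
Suppose that there are locally bounded functions $V_0\ge0$ and $V_1>0$, with $V_0>0$ on some interval, such that
\[
 \ps{Lv}{v}\ge\int V_0\xi^2+\int V_1\zeta^2,\quad\forall v\in X_0 .
\]
Then $L$ is invertible, it has exactly one negative eigenvalue, and $\ps{\phi}{L^{-1}\phi}<0$.
\end{lemma}

\begin{proof}
Convergence in $X$ implies locally uniform convergence of $\xi$ and $\zeta$. By Fatou's lemma, the inequality holds on $X$. Hence $\ps{Lv}{v}>0$ on $X\setminus\{0\}$, and a subspace on which this form is non-positive has dimension at most one. On the other hand,
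\begin{equation}\label{eq:translation}
 L\phi'=-\frac{d-1}{r^2}\,\phi',
\end{equation}
so $\ps{L\phi'}{\phi'}<0$. The essential spectrum of $L$ is $[\omega,\infty[$. Thus $L$ has exactly one negative eigenvalue and no kernel.

Let $w=L^{-1}\phi$, so that $\ps{Lw}{w}=\ps{\phi}{w}$. This number is not zero, for otherwise $w\in X$, contradicting positivity on $X$. Therefore $H^1_\rad=X\oplus\R w$, and this sum is orthogonal for the form of $L$. Since the form takes negative values, $\ps{\phi}{w}<0$.
\end{proof}

\section{Concave nonlinearities}\label{sec:concave}

\subsection{A pointwise estimate}
The next lemma rests on the sign of a Pohozaev function, a standard device for radial equations.

\begin{lemma}\label{lem:poho}
Under the assumptions of Theorem~\ref{theo:concave}, $\dot s>0$ and $4\dot s+r^2h\ge0$ on $\R$.
\end{lemma}

\begin{proof}
Define
\[
 \bar n(\sigma)=\frac d2\int_0^1n(\theta\sigma)\theta^{d/2-1}d\theta,
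\]
so that $\phi^2\bar n(\phi^{4/d})$ is twice the primitive of $f$. The function $\bar n$ is concave. Using $n(\sigma)-n(\theta\sigma)\ge(1-\theta)\sigma n'(\sigma)$, we find
\begin{equation}\label{eq:nbar}
 n-\bar n=\frac2d\,\sigma\bar n'\ge\frac2{d+2}\,\sigma n' .
\end{equation}
The quantity $\phi'^2+\phi^2(\bar n-\omega)$ decreases to $0$ as $r\to\infty$, so $\bar n(\sigma_0)>\omega$. Also $n(\sigma_0)>\omega$, because $\phi$ is maximal at the origin and is not constant.

Consider
\[
 P=r^d\big(\phi'^2+\phi^2(\bar n-\omega)\big)+(d-2)r^{d-1}\phi\phi'=N\big(\dot s-r^2(n-\bar n)\big).
\]
It vanishes at $\tau=\pm\infty$, and
\[
 \dot P=r^d\phi^2\big(j(\sigma)-2\omega\big),\qquad
 j=d\bar n-(d-2)n=2\bar n-\frac{2(d-2)}d\,\sigma\bar n' .
\]
On the interval where $\bar n'\ge0$, we have $j'=\frac4d\bar n'-\frac{2(d-2)}d\sigma\bar n''\ge0$. On the interval where $\bar n'\le0$, we have $j\ge2\bar n(\sigma_0)>2\omega$. Since $\sigma$ decreases with $\tau$, it follows that $\dot P$ is first non-negative and then non-positive. Hence $P\ge0$.

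At a point where $n'(\sigma)\ge0$, \eqref{eq:nbar} now yields
\[
 \dot s\ge r^2(n-\bar n)\ge\frac d{2(d+2)}\,r^2|h|\ge\frac14r^2|h| .
\]
Moreover $n>\bar n$ there, since $n$ is non-decreasing on $[0,\sigma]$ and $n(\sigma)>0=n(0)$.

The points where $n'(\sigma)<0$, if any, form an interval $]-\infty,\tau_0[$, on which $h>0$ and $n>\omega$. Differentiating \eqref{eq:s} gives
\[
 \frac d{d\tau}(N\dot s)=Nr^2\big(2(n-\omega)+sh\big)>0
\]
on this interval. As $N\dot s\to0$ at $-\infty$, we get $\dot s>0$ there too.
\end{proof}

\subsection{Proof of Theorem~\ref{theo:concave}}
Expanding the square and using \eqref{eq:s}, we have
\[
 0\le\int N\big(\dot\zeta+(\lambda-1)\zeta\big)^2=\int N\Big(\dot\zeta^2+\big(\dot s-(\lambda-1)^2\big)\zeta^2\Big).
\]
Lemmas~\ref{lem:identity} and~\ref{lem:poho} therefore imply, for $v\in X_0$,
\[
 \ps{Lv}{v}\ge\frac14\int N\big(5\dot s+r^2h+(\lambda+1)^2\big)\zeta^2+\int C\xi^2
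 \ge\frac14\int N\dot s\,\zeta^2+\int C\xi^2 .
\]
By \eqref{eq:CH}, $C\ge0$ and $C\not\equiv0$. Lemma~\ref{lem:abstract} concludes the proof. \qed

\subsection{Proof of Corollary~\ref{cor:power}}
By \cite[Theorem~2]{LRN}, the ground state is unique, radially decreasing and non-degenerate, and $\phi<1$. Here $n(\sigma)=\sigma^\alpha-\sigma^\gamma$, with $\alpha=\frac d4(q-1)$ and $\gamma=\frac d4(p-1)$. The assumptions read $0<\alpha\le1$, $\gamma>\alpha$ and $\alpha+\gamma\ge1$. They imply $\gamma(1-\gamma)\le\alpha(1-\alpha)$, so for $0<\sigma\le1$,
\[
 \sigma^2n''=\gamma(1-\gamma)\sigma^\gamma-\alpha(1-\alpha)\sigma^\alpha\le\alpha(1-\alpha)(\sigma^\gamma-\sigma^\alpha)\le0 .
\]
As $n$ is not linear, Theorem~\ref{theo:concave} applies. \qed

\section{A priori estimates in 3D}\label{sec:apriori}

In this section and the next, $d=3$, $f(\phi)=\phi^3-\phi^5$ and $\phi=\phi_\omega$. We write
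\[
 \rho=\phi^2,\qquad\rho_0=\phi(0)^2,\qquad a=r^2\rho .
\]
Then $N=r\rho$, $Na=r^3\rho^2$, and
\begin{equation}\label{eq:3Dcoef}
 r^2h=a(4\rho-2),\qquad C=Nas\,(8\rho-1).
\end{equation}
The coefficient $C$ is now negative for large $r$, and we need quantitative information on the profile.

\subsection{Auxiliary functions}
We have
\[
 \dot\rho=-2s\rho,\qquad\dot a=2(1-s)a,\qquad\dot s=s^2-s+a(1-\rho)-\omega r^2 .
\]
Introduce
\[
 Y=\dot s-s+1,\qquad Z=a(1-2\rho)-Y,\qquad A=a\Big(1-\frac43\rho\Big),\qquad B=Y-\frac A2 .
\]
Direct computations give
\begin{gather}
 Z=r^2(\omega-\rho^2)-(s-1)^2,\qquad\dot Y=-2sZ,\qquad\dot Z=2Z-2(s-1)Y+4sa\rho,\label{eq:YZ}\\
 \frac d{d\tau}(\rho Y)=-2sa\rho(1-2\rho),\qquad\frac d{d\tau}(\rho B)=-\rho A.\label{eq:YB}
\end{gather}
Both $\rho Y$ and $\rho B$ tend to $\rho_0$ at $-\infty$ and to $0$ at $+\infty$. By \eqref{eq:YB}, each of them is non-decreasing on a (possibly empty) half-line and decreasing afterwards. Consequently,
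\begin{equation}\label{eq:positive}
 Y>0,\qquad B>0,\qquad\text{and}\quad Y\ge\rho_0/\rho\quad\text{where }\rho\ge\tfrac12 .
\end{equation}
Integrating \eqref{eq:YB} from $+\infty$ also gives $Y(\tau)\le\sup_{[\tau,\infty[}a$, so $Y\to0$ at $+\infty$. Since $\dot s\ge Y>0$ when $s\ge1$, there is exactly one $\tau_1$ with $s(\tau_1)=1$, and $s$ increases on $[\tau_1,\infty[$.

\subsection{Estimates valid at all frequencies}

\begin{lemma}\label{lem:sdot}
We have $\dot s\ge\min(s,1)$ on $\R$.
\end{lemma}

\begin{proof}
\noindent{\bf Step 1. $Y$ increases and then decreases.}
At a zero of $Z$, we have $a(1-2\rho)=Y>0$, so $\rho<\frac12$, and \eqref{eq:YZ} gives
\[
 \dot Z=2a(1-2\rho)(1-\Upsilon),\qquad\Upsilon=s\,\frac{1-4\rho}{1-2\rho}.
\]
On $\{\rho<\frac12\}$, we have $\Upsilon<1$ except possibly on the half-line $\{s>1,\ \rho<\frac14\}$, where $\Upsilon$ increases strictly to $\infty$. So there is $\tau_\sharp$ such that $\dot Z>0$ at each zero before $\tau_\sharp$, and $\dot Z<0$ at each zero after $\tau_\sharp$. If $Z$ were negative at some point of $[\tau_\sharp,\infty[$, it would stay negative, and $Y$ could not tend to $0$. Since $Z\to-1$ at $-\infty$, we conclude that $Z$ is negative up to some point and non-negative afterwards. Thus $Y$ first increases from its limit $1$, and is then non-increasing.

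\smallbreak
\noindent{\bf Step 2. A bound on $Z$.}
Let $\tau$ be such that $Y(\tau)\le1$. By Step~1, $Y\le1$ and $Z\ge0$ on $[\tau,\infty[$. Hence $\dot s\le s$ and $\rho<\frac12$ there. For $t\ge0$ we get $s(\tau+t)\le s(\tau)e^t$, and therefore
\[
 (\rho A)(\tau+t)\ge(\rho A)(\tau)\exp\big(2t-4s(\tau)(e^t-1)\big).
\]
Integrating in $t$ and using \eqref{eq:YB}, we obtain at the point $\tau$
\[
 B\ge A\int_0^\infty(1+x)e^{-4sx}dx=A\Big(\frac1{4s}+\frac1{16s^2}\Big).
\]
Since $Y=\frac A2+B$ and $Z\le A-Y$, it follows that
\begin{equation}\label{eq:Zbound}
 Z\le\frac{2s-1}{2s+1}\,Y,\qquad\text{and}\qquad Z\le\frac3{13}\,Y\quad\text{if }s=1 .
\end{equation}

\smallbreak
\noindent{\bf Step 3. The region $s\le1$.}
By Step~1, it suffices to show that $Y(\tau_1)\ge1$. Suppose not, so that $Z(\tau_1)\le\frac3{13}$. For $\tau\le\tau_1$,
\[
 r^2(\omega-\rho^2)\le e^{2(\tau-\tau_1)}Z(\tau_1),\qquad\text{hence}\qquad
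 \dot Y\ge2s(1-s)^2-\frac6{13}e^{2(\tau-\tau_1)} .
\]
Integration yields
\[
 Y(\tau)+\int_\tau^{\tau_1}2s(1-s)^2\,d\tau'\le\frac{16}{13}.
\]
In particular $\dot s\le s+\frac3{13}$ on $]-\infty,\tau_1]$. Letting $\tau\to-\infty$, we infer
\[
 \frac3{13}\ge\int_{-\infty}^{\tau_1}2s(1-s)^2\,d\tau
 \ge\int_0^1\frac{2x(1-x)^2}{x+\frac3{13}}\,dx
 \ge\frac{1/6}{\frac25+\frac3{13}}=\frac{65}{246}.
\]
The last inequality is Jensen's, for the probability density $12x(1-x)^2$, whose mean is $\frac25$. Since $\frac{65}{246}>\frac14>\frac3{13}$, this is a contradiction.

\smallbreak
\noindent{\bf Step 4. The region $s\ge1$.}
We know that $\dot s(\tau_1)\ge1$. If $\dot s=1$ at some $\tau\ge\tau_1$, then $Y=2-s\in\,]0,1]$, and \eqref{eq:Zbound} gives
\[
 \ddot s=\dot s-2sZ\ge1-\frac{2s(2-s)(2s-1)}{2s+1}>0 .
\]
For the last inequality, use $s(2-s)\le1$ if $s<\frac32$, and $s(2-s)\le\frac34$ if $\frac32\le s<2$. Hence $\dot s$ cannot fall below $1$.
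\end{proof}

In view of \eqref{eq:translation}, the positive function $y=-\phi'/\phi$ solves $\mathcal Ay+2y=0$. Therefore
\begin{equation}\label{eq:hardy}
 \int N\big(\dot\psi^2+(2+r^2h)\psi^2\big)\ge0
 \quad\text{whenever }\psi,\dot\psi\in L^2(N\,d\tau).
\end{equation}
Indeed, for compactly supported $\psi$ the left side equals $\int Ny^2|\frac d{d\tau}(\psi/y)|^2$, and the general case follows by truncation. This leads us to consider
\[
 W=H-2-r^2h=6Y+2s-2 .
\]

\begin{lemma}\label{lem:W}
We have $W\ge a(3-4\rho)_++\frac53$ on $\R$.
\end{lemma}

\begin{proof}
Where $\rho\ge\frac34$, \eqref{eq:positive} gives $Y\ge1$, so $W\ge4$. In general $W=3A+6B+2s-2$, so it suffices to show that
\[
 D:=B+\frac s3-\frac{11}{18}\ge0 .
\]
This is clear when $s\ge\frac{11}6$. By \eqref{eq:YB}, $\dot B=2(s+1)B-2Y$, and so
\[
 \dot D=2(s+1)D+\ell(s)-\frac53\dot s,\qquad\ell(s)=\frac19\big(-6s^2+23s-7\big).
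\]
We have $\frac53s-\ell=\frac19(6s^2-8s+7)>0$, and $\frac53-\ell=\frac19(11-6s)(2-s)\ge0$ for $s\le\frac{11}6$. By Lemma~\ref{lem:sdot}, $\dot D\le2(s+1)D$ as long as $s\le\frac{11}6$. Integrating backwards from the point where $s=\frac{11}6$, we get $D>0$.
\end{proof}

\subsection{Ground states of large amplitude}

\begin{lemma}\label{lem:barrier}
If $\rho_0\ge\frac34$, then
\[
 s\ge\underline s(\rho):=\frac{3-4\rho}{2(1+\rho)}\quad\text{wherever }\rho\le\frac34 .
\]
\end{lemma}

\begin{proof}
On $\{\rho\ge\frac12\}$, we have $\dot Y\ge2sY$. So $\Xi=\dot s-2s=Y-1-s$ satisfies $\dot\Xi\ge(2s-1)\Xi+2s^2$. Thus $N\Xi$ increases from $0$, which means $\dot s>2s$. For $\frac12\le\rho\le\frac34$, this gives
\[
 s>\log\frac{\rho_0}\rho\ge1-\frac43\rho\ge\underline s(\rho).
\]
On $\{\rho\le\frac12\}$, the inequality $Y\ge A/2$ implies
\[
 \frac{\dot Y}Y\ge2s\Big(1-\frac{2(1-2\rho)}{1-\frac43\rho}\Big)=\frac d{d\tau}\log\big(\rho(3-4\rho)\big).
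\]
By \eqref{eq:positive}, $Y\ge\frac32$ at $\rho=\frac12$. Hence $Y\ge3\rho(3-4\rho)$ for $\rho\le\frac12$.

Now $\frac d{d\tau}\underline s(\rho)=\kappa s$, where $\kappa=7\rho/(1+\rho)^2$. It remains to check that $\dot s>\kappa s$ at any point where $s=\underline s(\rho)$ and $\rho\le\frac12$. Recall that $\dot s=s+Y-1$.

$\bullet$ If $\frac14\le\rho\le\frac12$, then $Y-1\ge\frac12$, while $(\kappa-1)s\le\frac59\cdot\frac45=\frac49$.

$\bullet$ If $\frac15\le\rho\le\frac14$, then $Y-1\ge\frac8{25}$, while $(\kappa-1)s\le\frac3{25}$.

$\bullet$ If $\rho\le\frac15$, then $\kappa\le\frac{35}{36}$. Also $\kappa s=\frac{7\rho(3-4\rho)}{2(1+\rho)^3}<1$, because $34\rho^2-15\rho+2>0$. Thus $\kappa s<\min(s,1)\le\dot s$.
\end{proof}

\section{Critical points of the mass in 3D}\label{sec:critical}

\subsection{Location of the critical points}

\begin{proposition}\label{prop:large}
If $\rho_0\ge\frac34$, then $\M'(\omega)>0$.
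\end{proposition}

\begin{proof}
Let $\Theta=Na(3-4\rho)_+$, and let $v\in X_0$. By \eqref{eq:identity}, \eqref{eq:hardy} and Lemma~\ref{lem:W},
\[
 4\ps{Lv}{v}\ge\int\Big(\Theta+\frac53N\Big)\zeta^2+4\int C\xi^2 .
\]
We have $\int\Theta\zeta^2\ge\int\Theta(2\xi\zeta-\xi^2)=-\int(\dot\Theta+\Theta)\xi^2$. Therefore
\[
 4\ps{Lv}{v}\ge\frac53\int N\zeta^2+\int\big(4C-\dot\Theta-\Theta\big)\xi^2 .
\]
The last weight equals $4C>0$ where $\rho>\frac34$, and it equals $8Na(1+\rho)\big(s-\underline s(\rho)\big)$ where $\rho<\frac34$. It is non-negative by Lemma~\ref{lem:barrier}, and positive for large $r$. Lemma~\ref{lem:abstract} applies.
\end{proof}

In the complementary range, the amplitude increases with the frequency.

\begin{lemma}\label{lem:center}
If $\rho_0\le\frac34$, then $v=\partial_\omega\phi_\omega$ satisfies $v(0)>0$.
\end{lemma}

\begin{proof}
Let $\chi$ be a solution of $L\chi=0$ on $]0,\infty[$ which decays at infinity and is positive for large $r$. It must vanish somewhere, since $L$ has a negative eigenvalue. It cannot vanish twice, since its restrictions to the two outermost nodal intervals would then contradict Proposition~\ref{prop:known}~(2). Denote its zero by $r_*$, and let $\rho_*=\rho(r_*)$. As $L$ has no kernel, $r\chi\to-c$ as $r\to0$, for some $c>0$.

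Let $g(\rho)=\rho-\rho^2-\omega$. Green's formula, together with $Lv=-\phi$ and $L(r\phi')=2g\phi$, gives
\begin{gather*}
 \int_0^\infty\chi\phi\,r^2dr=c\,v(0),\qquad\int_0^\infty\chi\phi g\,r^2dr=0,\\
 2\int_{r_*}^\infty\chi\phi g\,r^2dr=-r_*^3\phi'(r_*)\chi'(r_*)>0 .
\end{gather*}
Hence $g$ is positive somewhere on $]0,\rho_*[$. Since $g$ is concave and $g(\rho_0)>0$, the number $\gamma=\min(g(\rho_*),g(\rho_0))$ is positive, and $g\ge\gamma$ on $[\rho_*,\rho_0]$. It follows that
\[
 \gamma c\,v(0)=\int_0^\infty\chi\phi(\gamma-g)\,r^2dr\ge\int_{r_*}^\infty\chi\phi(\gamma-g)\,r^2dr=:I .
\]
If $\gamma=g(\rho_*)$, then $\rho_*<\frac12$, so $g<\gamma$ on $]0,\rho_*[$, and $I>0$.

Otherwise $\gamma=g(\rho_0)$ and $\rho_*>1-\rho_0$. By \eqref{eq:translation}, the function $\eta=\chi/|\phi'|$ satisfies
\[
 r^2\phi'^2\eta'=2\int_r^\infty\phi'^2\eta\,dr'>0\qquad(r\ge r_*).
\]
Define $\nu(\rho)=r^2\eta$ for $\rho\le\rho_*$, and $\nu(\rho)=0$ for $\rho_*\le\rho\le\rho_0$. This function of $\rho$ is non-increasing, and strictly decreasing on $]0,\rho_*[$. Therefore
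\begin{align*}
 2I&=\int_0^{\rho_0}\nu(\rho)(\rho_0-\rho)(1-\rho_0-\rho)\,d\rho\\
 &>\nu(1-\rho_0)\int_0^{\rho_0}(\rho_0-\rho)(1-\rho_0-\rho)\,d\rho
 =\nu(1-\rho_0)\,\rho_0^2\Big(\frac12-\frac23\rho_0\Big)\ge0 .\qedhere
\end{align*}
\end{proof}

\subsection{Non-degeneracy}

\begin{proposition}\label{prop:convex}
If $\M'(\omega)=0$, then $\M''(\omega)>0$.
\end{proposition}

\begin{proof}
By Proposition~\ref{prop:large}, $\rho_0<\frac34$. The function $v=\partial_\omega\phi_\omega$ belongs to $X$ and solves $Lv=-\phi$. Let $\xi,\zeta$ be given by \eqref{eq:xi}.

Near the origin, $\xi$ is a smooth function of $r^2$, so its $\tau$-derivatives are $O(r^2)$. At infinity, the usual comparison argument shows that $v$ and its derivatives are $O(e^{-(\sqrt\omega-\delta)r})$ for each $\delta>0$. Hence $\xi$ and its derivatives are $O(e^{\delta r})$ for each $\delta>0$. Since $N=O(r)$ at the origin and $N=O(e^{-2\sqrt\omega r})$ at infinity, these bounds justify the integrations by parts and truncations below.

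\smallbreak
\noindent{\bf Step 1. Signs of $\xi$ and $\zeta$.}
If $\Omega$ is a component of $\{v>0\}$, then $\ps{L(v\mathbf 1_\Omega)}{v\mathbf 1_\Omega}=-\ps{\phi}{v\mathbf 1_\Omega}<0$. So there is only one component, and by Lemma~\ref{lem:center} it is a ball centered at the origin. Since $\ps{v}{\phi}=0$, and since $v$ cannot vanish on an interval, this implies
\[
 \xi>0,\qquad\xi_0:=\xi(-\infty)>0 .
\]

Next, $\lambda\phi\in X$ and $L(\lambda\phi)=k\phi$ with $k$ non-constant. So $v$ and $\lambda\phi$ are linearly independent. As $\ps{Lv}{v}=\ps{Lv}{\lambda\phi}=0$, Proposition~\ref{prop:known}~(2) forces
\begin{equation}\label{eq:intC}
 \int C=\ps{L(\lambda\phi)}{\lambda\phi}>0 .
\end{equation}
In view of \eqref{eq:3Dcoef}, $C$ is thus first positive and then negative.

We have $\ps{Lv}{w}=0$ for all $w\in X$. Polarizing \eqref{eq:identity}, we obtain
\begin{equation}\label{eq:Pi}
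 \dot\Pi=4C\xi,\qquad\text{where}\quad\Pi=-\frac d{d\tau}(N\dot\zeta)+NH\zeta .
\end{equation}
Since $\Pi$ vanishes at $\pm\infty$, we infer $\Pi>0$. Multiplying by $\zeta_-=\max(-\zeta,0)$ and using \eqref{eq:hardy}, we find $\int NW\zeta_-^2\le-\int\Pi\zeta_-\le0$. Hence $\zeta\ge0$.

\smallbreak
\noindent{\bf Step 2. The tail of $C$.}
Define $\vartheta$ by $Na\,\vartheta(\tau)=-4\int_\tau^\infty C\,d\tau'$. We claim that
\begin{equation}\label{eq:theta}
 \vartheta\le\frac{17}{10}.
\end{equation}
By \eqref{eq:intC}, $\vartheta\to-\infty$ at $-\infty$. Since $s$ is increasing, $\vartheta\le\frac{4s}{4s-3}$ when $s\ge1$, so $\limsup_{+\infty}\vartheta\le1$. If \eqref{eq:theta} fails, then $\vartheta$ attains a maximum larger than $\frac{17}{10}$. We have
\[
 \dot\vartheta=(4s-3)\vartheta+4s(8\rho-1).
\]
At the maximum, $\dot\vartheta=0$, and
\[
 0\ge\ddot\vartheta=4\dot s(\vartheta+8\rho-1)-64s^2\rho
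 =\frac{3\dot s}s\,\vartheta-8s^2+2s(4s-3)\vartheta .
\]
By Lemma~\ref{lem:sdot}, this gives
\[
 \frac1\vartheta\ge1-\frac3{4s}+\frac{3\min(s,1)}{8s^3}\ge1-\frac1{\sqrt6}>\frac{10}{17},
\]
a contradiction. (The middle expression is at least $\frac58$ for $s\le1$, and on $s\ge1$ it is minimal at $s^2=\frac32$.) From \eqref{eq:intC}, \eqref{eq:theta} and $\zeta\ge0$, we deduce
\begin{equation}\label{eq:Cxi3}
 \int C\xi^3=\xi_0^3\int C-\frac34\int Na\,\vartheta\,\xi^2\zeta\ge-\frac{51}{40}\int Na\,\xi^2\zeta .
\end{equation}

\smallbreak
\noindent{\bf Step 3. The third variation.}
Differentiating $Lv=-\phi$ in $\omega$ gives $L\partial_\omega v=f''(\phi)v^2-2v$. Hence
\begin{equation}\label{eq:M2}
 \frac12\M''=\ps vv+\ps{\phi}{\partial_\omega v}=3\ps vv-\ps{f''(\phi)v^2}{v}.
\end{equation}
To express this in terms of $\xi$, let $\xi$ denote for a moment any smooth compactly supported function, and let $\zeta=\dot\xi$. For small $\eps$, define $\phi^\eps$ by
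\[
 \phi^\eps\big(re^{-\eps\xi}\big)=\phi(r)\,e^{3\eps\xi/2}J^{-1/2},\qquad J=1-\eps\zeta .
\]
This deformation preserves the mass. We have $\phi^\eps=\phi+\eps v_\xi+\frac{\eps^2}2w_\xi+O(\eps^3)$, where $v_\xi=\phi(\lambda\xi+\zeta/2)$. The quotient $w_\xi/\phi$ is a quadratic form in $(\xi,\zeta,\dot\zeta)$ whose coefficients are polynomials in $s$ and $\dot s$. With the energy normalized as $E=\frac12\|\nabla\cdot\|_{L^2}^2-\frac14\|\cdot\|_{L^4}^4+\frac16\|\cdot\|_{L^6}^6$, the function $\phi$ is a critical point of $E+\frac\omega2M$. Consequently,
\begin{equation}\label{eq:third}
 \frac{d^3}{d\eps^3}E(\phi^\eps)\Big|_{\eps=0}=3\ps{Lv_\xi}{w_\xi}-\ps{f''(\phi)v_\xi^2}{v_\xi},
 \qquad\ps{\phi}{w_\xi}=-\ps{v_\xi}{v_\xi}.
\end{equation}

We now compute $E(\phi^\eps)$. Since $\int N(\lambda-1)=0$, we have $\|\nabla\phi\|_{L^2}^2=\int N(\lambda^2-\frac34)$, and the same formula applies to $\phi^\eps$. At the displaced point, $N\,d\tau$ becomes $Ne^{2\eps\xi}d\tau$, and $\lambda$ becomes $\lambda J^{-1}+\frac\eps2\dot\zeta J^{-2}$. The square of the latter contains the cross term $\frac\lambda2\frac d{d\tau}(J^{-2})$, which we integrate by parts. The outcome is
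\begin{align*}
 E(\phi^\eps)={}&\frac12\int Ne^{2\eps\xi}\Big(\frac{\dot s}{2J^2}+\frac\lambda J-\frac34+\frac{\eps^2\dot\zeta^2}{4J^4}\Big)\\
 &-\frac14\int Na\,\frac{e^{3\eps\xi}}J+\frac16\int Na\rho\,\frac{e^{6\eps\xi}}{J^2}.
\end{align*}
The term containing $\dot\zeta^2$ contributes $\int N(\frac32\xi+3\zeta)\dot\zeta^2$ to the third derivative. The remaining terms have the form $\int e^{j\eps\xi}\sum_ic_i(\eps\zeta)^i$ with $j=2,3,6$, and each contributes
\[
 \int j^2(jc_0-\dot c_1)\xi^3+6jc_2\,\xi\zeta^2+6c_3\,\zeta^3 .
\]
Using $\ddot s=\dot s-2sZ$, one finds that $jc_0-\dot c_1$ equals $Nas(1-2\rho)$, $-Nas$ and $2Nas\rho$, respectively. The third derivative in \eqref{eq:third} is therefore
\begin{equation}\label{eq:T}
\begin{aligned}
 T(\xi)=\int N\Big\{&as(64\rho-5)\xi^3+\Big(9\dot s+6\lambda+a\big(18\rho-\tfrac92\big)\Big)\xi\zeta^2\\
 &+\Big(6\dot s+3\lambda+a\big(4\rho-\tfrac32\big)\Big)\zeta^3+\big(\tfrac32\xi+3\zeta\big)\dot\zeta^2\Big\}.
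\end{aligned}
\end{equation}

Return to the function $\xi$ associated with $v=\partial_\omega\phi_\omega$. Apply \eqref{eq:third} to $\theta(\tau/R)\xi$, where $\theta$ is a smooth cutoff equal to $1$ near $0$, and let $R\to\infty$. By the bounds stated at the beginning of the proof, the corresponding functions $v_\xi$ and $w_\xi$ converge in $H^1$, and the integrals \eqref{eq:T} converge. In the limit, $v_\xi=v$ and $\ps{Lv}{w_\xi}=-\ps{\phi}{w_\xi}=\ps vv$. Comparing with \eqref{eq:M2}, we get $\frac12\M''=T(\xi)$.

\smallbreak
\noindent{\bf Step 4. Conclusion.}
Multiplying \eqref{eq:Pi} by $\frac34\xi^2$ and integrating by parts yields
\[
 0=3\int C\xi^3+\frac32\int N\xi\big(\dot\zeta^2+H\zeta^2\big)-\int N(\lambda-1)\zeta^3 .
\]
Subtracting this from \eqref{eq:T}, we obtain
\begin{align*}
 \frac12\M''={}&5\int C\xi^3+3\int Nas\,\xi^3+\int Na\big(12\rho-\tfrac32\big)\xi\zeta^2\\
 &+\int N\Big(\big(H-1+\tfrac a2\big)\zeta^3+3\zeta\dot\zeta^2\Big).
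\end{align*}
The first term is bounded below by \eqref{eq:Cxi3}. For the second one, integrating the derivative of $Na\,\xi^3$ gives
\[
 \int Nas\,\xi^3=\frac34\int Na\,(\xi^3+\xi^2\zeta).
\]
In the last term, $3\zeta\dot\zeta^2=\frac43\dot\psi^2$ with $\psi=\zeta^{3/2}$, so \eqref{eq:hardy} applies. By Lemma~\ref{lem:W}, the resulting coefficient of $N\zeta^3$ satisfies
\[
 H-1+\frac a2-\frac43(2+r^2h)=W-\frac53+a\Big(\frac76-\frac43\rho\Big)\ge a\Big(\frac{25}6-\frac{16}3\rho\Big).
\]
Altogether,
\[
 \frac12\M''\ge\int Na\,\xi^3F\Big(\rho,\frac\zeta\xi\Big),\qquad
 F(\rho,x)=\frac94-\frac{33}8x+\Big(12\rho-\frac32\Big)x^2+\Big(\frac{25}6-\frac{16}3\rho\Big)x^3 .
\]
The function $F$ is affine in $\rho$, and $0<\rho<\frac34$. For $x\ge0$,
\begin{align*}
 24F(0,x)&=100x^3-36x^2-99x+54\\
 &=100(x-0.71)^2(x+1.06)+1.11\,x+0.5654>0,\\
 F(\tfrac34,x)&\ge\frac94-\frac{33}8x+\frac{15}2x^2>0,
\end{align*}
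the last polynomial having a negative discriminant. Hence $\M''(\omega)>0$.
\end{proof}

\section{Orbital stability and energy minimizers}\label{sec:stability}

\subsection{Two-dimensional case}
Theorem~\ref{theo:concave}, applied with $n(\sigma)=\sigma-\sigma^2$, gives $\M'>0$ on $]0,\frac3{16}[$. Items (1) and (2) of Theorem~\ref{theo:2D} then follow from Proposition~\ref{prop:known}~(3)--(4). By Proposition~\ref{prop:known}~(5), the set $\mathcal E(\M(\omega))$ is a non-empty union of ground state orbits. Since $\M$ is injective, only $\mathcal O_\omega$ can occur. This proves Theorem~\ref{theo:2D}.

\subsection{Three-dimensional case}
The function $\M$ tends to infinity at both ends of $]0,\frac3{16}[$, so it has a minimum point $\omega_*$. By Proposition~\ref{prop:convex}, each critical point of $\M$ is a strict local minimum. Two such points would enclose a local maximum, so $\omega_*$ is the only one. This proves the claims on $\M'$ and $\M''$ in Theorem~\ref{theo:3D}, as well as item~(2). It also proves item~(1) for $\omega\ne\omega_*$.

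At $\omega_*$, we use the degenerate instability criterion of Comech and Pelinovsky \cite{CP}, in the form given by Ohta \cite[Corollary~2]{Ohta11}. It states that a standing wave with $\M'=0$ and $\M''\ne0$ is unstable modulo phase, provided that the energy is $C^3$, the branch is $C^2$, and the Hessian of the action has one negative eigenvalue, has kernel spanned by $i\phi_\omega$, and has the rest of its spectrum positive and away from zero. In the complex space $H^1_\rad(\R^3)$, these assumptions follow from Proposition~\ref{prop:known} and from the positivity of $\phi_\omega$. Translations do not restore stability. Indeed, if a radial function is $\eps$-close to $e^{i\theta}\phi_\omega(\cdot-y)$, then $\|\phi_\omega(\cdot-y)-\phi_\omega(\cdot+y)\|_{H^1}\le2\eps$, which forces $y$ to be small. Hence $\phi_{\omega_*}$ is unstable.

Finally, suppose that $\phi_\omega\in\mathcal E(\mu)$. The second-order condition for a constrained minimum gives $\ps{Lv}{v}\ge0$ on $X$. If we had $\M'(\omega)<0$, then $w=L^{-1}\phi_\omega$ would satisfy $\ps{Lw}{w}>0$, and $L$ would be non-negative on $X\oplus\R w=H^1_\rad$. This is false, so $\omega\ge\omega_*$. Since $\M$ is injective on $[\omega_*,\frac3{16}[$, item~(3) follows from Proposition~\ref{prop:known}~(5). The proof of Theorem~\ref{theo:3D} is complete.

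\end{document}
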